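\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cY{\mathcal{Y}}
\def\<{\langle}
\def\>{\rangle}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Condition}[Theorem]{Condition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{Fourier's law and approximation of the thermal conductivity by periodization for anharmonic chains with conservative noise.\protect\footnotetext{AMS {\it Subject Classification}. Primary 82C70, 60K35; secondary 35B27.}\protect\footnotetext{{\it Key words and phrases}. Fourier's law, Green--Kubo formula, periodization, anharmonic chain.}}
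\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study heat conduction in a chain of anharmonic oscillators with interaction $V$, $0<c\le V''\le C$, perturbed by an energy conserving noise which acts on the velocities only: random changes of sign, random rotations of neighbouring pairs, or both. The noise may be arbitrarily weak and $V$ need not be close to quadratic. We prove that small perturbations of equilibrium relax according to the heat equation, with the conductivity $\kappa\in(0,\infty)$ given by the Green--Kubo formula. When the rotations are present we also prove that
$$\lim_{N\to\infty}\kappa_N^{\rm per}=\lim_{N\to\infty}\kappa_N^{\rm open}=\kappa .$$
Here $\kappa_N^{\rm per}$ is the conductivity of the chain periodized on $N$ sites, and $\kappa^{\rm open}_N/N$ is the linear response of the stationary heat current through $N$ particles placed between two thermostats. The second equality is Fourier's law.\\
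These results follow from one local theorem. Its proof rests on a position operator on the space of observables, whose functions commute with the generator up to the same error as cutoff functions do with an elliptic operator in divergence form.
\end{abstract}

\tableofcontents

\section{Introduction}
An effective conductivity is defined through an infinite system, whereas computations and measurements are made on finite samples. For elliptic operators with ergodic coefficients, symmetric or not, H. Owhadi \cite{Owh03} proved that the conductivities of periodized samples converge to that of the medium. His proof multiplies potentials and stream matrices by a cutoff function. The question came from systems with infinitely many degrees of freedom \cite{GOS01}, \cite{LOV02}. There no cutoff function is at hand. The usual substitute, the non-gradient method of S.R.S. Varadhan \cite{Var93}, requires a spectral gap for the symmetric part of the generator and some form of sector condition for the antisymmetric part.

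The classical instance of the question is Fourier's law for a chain of anharmonic oscillators \cite{BLR00}. One wants to show that the Green--Kubo integral of the infinite chain governs both the relaxation of a temperature profile and the current through a long chain between two thermostats. Since the Hamiltonian problem is out of reach, it is customary after \cite{FFL94} to add a noise which acts on the velocities and conserves the energy. For harmonic springs the problem is then solved, see \cite{BO05} for random rotations and \cite{Sim13} for random flips. These proofs use the fact that the second moments obey closed equations.

For anharmonic springs the equations do not close, and both requirements of the non-gradient method fail because the noise does not see the positions. The closest results known to us are the following. C. Bernardin and S. Olla \cite{BO11} proved that the Green--Kubo limit exists for random flips, without identifying it as a conductivity. S. Olla and M. Sasada \cite{OS13} obtained the Gaussian limit of the equilibrium energy fluctuations, for a noise which also moves the positions and for nearly quadratic $V$. A weak coupling limit is treated in \cite{LO12}, and self-consistent reservoirs, which conserve energy only on average, in \cite{BLLO09}. We refer to \cite{Oll19} for the conjectured macroscopic equations.

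In this paper we identify the Green--Kubo limit as the conductivity, for the two standard velocity noises and far from the harmonic case. Theorem \ref{main} says that every state close to equilibrium and nearly stationary satisfies Fourier's law locally. We deduce the convergence of periodized conductivities (theorem \ref{thper}), the heat equation (theorem \ref{thheat}) and the stationary Fourier law (theorem \ref{thopen}).

The new ingredient is a replacement for the cutoff function of \cite{Owh03}. We define the position of an observable as the logarithm of an exponentially weighted number operator. Its commutator with the Liouville operator is bounded and changes the parity in the velocities, so the noise controls it (proposition \ref{position}). The weighted estimate behind this fact is of the kind used for propagation bounds \cite{MPPT78} and in Nelson's commutator theorem \cite{RS75}. With this cutoff we can run the oscillating test function method of F. Murat and L. Tartar \cite{MT97}. We also use the time reversal argument of \cite{BLLO09}, \cite{BO11}, the bracket argument of \cite{FFL94}, and the hypocoercive test function of \cite{DMS15}.

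All our statements belong to linear response theory, and concern the unpinned one dimensional chain with bounded $V''$. With flips alone we obtain the heat equation, and periodization up to diffusive times. The two statements at infinite time need the rotations, at an arbitrarily small rate.

\section{General set up}
\subsection{The chain}
The state is $(r_x,p_x)_{x\in\Z}$, where $p_x$ is the velocity of the particle $x$ and $r_x$ is its distance to the particle $x-1$. The generator is $L=A+S$, with $A=\sum_xA_x$,
\begin{align}
A_x&=p_x(\partial_{r_x}-\partial_{r_{x+1}})+\big(V'(r_{x+1})-V'(r_x)\big)\partial_{p_x},\\
S&=\gamma_1\sum_x(\sigma_x-1)+\gamma_2\sum_xY_x^2,\qquad Y_x=p_x\partial_{p_{x+1}}-p_{x+1}\partial_{p_x}.
\end{align}
Here $\sigma_x$ changes $p_x$ into $-p_x$. The following is assumed throughout.
\begin{Condition}\label{cond}
$V$ is smooth, $0<\inf V''\le\sup V''<\infty$, and each derivative of $V$ grows at most polynomially. Moreover $\gamma_1,\gamma_2\ge0$ and $\Gamma:=2(\gamma_1+\gamma_2)>0$.
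\end{Condition}
Let $\mu$ be the product probability measure with marginals proportional to $e^{-p^2/2-V(r)}$. The equilibrium at temperature $T$ and tension $\tau$ reduces to this one if we rescale $(r,p)$ by $\sqrt T$ and replace $V$ by $(V(\sqrt Tr)-\tau\sqrt Tr)/T$, which preserves condition \ref{cond}. We write $\<\cdot,\cdot\>$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\mu)$, $L^*=S-A$, and $\tau_x$ for the shift, $\tau_xp_0=p_x$. A function is local if it depends on finitely many sites, and centered if its mean is zero. Constants $C$ never depend on $N$, $\ell$ or $\lambda$.

Let $c^r_x$ and $c^e_x$ be the stretch $r_x$ and the energy $p_x^2/2+V(r_x)$, minus their means. With $j^r_x=-p_x$ and $j^e_x=-p_xV'(r_{x+1})$ one has, for $\alpha\in\{r,e\}$,
\begin{equation}\label{cons}
Ac^\alpha_x=j^\alpha_{x-1}-j^\alpha_x,\qquad Sc^r_x=0,\qquad Sc^e_x=\gamma_2(p_{x+1}^2-2p_x^2+p_{x-1}^2).
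\end{equation}
We shall also use
\begin{equation}\label{bracket}
Lp_x=V'(r_{x+1})-V'(r_x)-\Gamma p_x,\qquad [A_x,A_{x+1}]=V''(r_{x+1})Y_x .
\end{equation}
For a function $F$ of the sites of $\Lambda_N=\{1,\dots,N\}$ put
$$D_N(F)=\frac{\gamma_1}2\sum_{x=1}^N\|\sigma_xF-F\|^2+\gamma_2\sum_{x=1}^{N-1}\|Y_xF\|^2 .$$
If $\Pi_x$ is the average over the rotations of $(p_x,p_{x+1})$, then $\|F-\Pi_xF\|\le\|Y_xF\|$. Hence, for every orthogonal transformation $O$ of this pair,
\begin{equation}\label{orth}
\|F\circ O-F\|\le2\|Y_xF\| .
\end{equation}
This applies to flips and to the exchange $\mathsf s_x$ of $p_x$ and $p_{x+1}$. Write $F^+$ and $F^-$ for the even and odd parts of $F$ under $p\to-p$. The operator $S$ preserves parity and $A$ changes it. Decomposing $F$ according to its parity in each $p_x$, we get for $N\ge2$
\begin{equation}\label{odd}
\|F^-\|^2\le\frac14\sum_{x=1}^N\|\sigma_xF-F\|^2\le CD_N(F).
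\end{equation}

\subsection{Orthogonal expansion}
\subsubsection{Local functions}
Put $a_x=\partial_{p_x}$ and $b_x=\partial_{r_x}$. Their adjoints are $a_x^*=p_x-a_x$ and $b_x^*=V'(r_x)-b_x$, and
\begin{equation}\label{ab}
A_x=a_x^*(b_x-b_{x+1})-(b_x^*-b_{x+1}^*)a_x,\qquad Y_x=a_x^*a_{x+1}-a_{x+1}^*a_x .
\end{equation}
In one variable,
\begin{equation}\label{bb}
\|b^*f\|^2=\|bf\|^2+\<V''f,f\>,
\end{equation}
so $b$ and $b^*$ have the same domain. The operator $b^*b$ is conjugate to a Schr\"odinger operator whose potential $V'^2/4-V''/2$ tends to infinity. It therefore has an orthonormal basis of smooth eigenfunctions $\psi_0=1,\psi_1,\dots$, with eigenvalues $0=\omega_0<\omega_1\le\dots\to\infty$. Let $H_n$ be the normalized Hermite polynomials.

A configuration is a non-zero family $\xi=(m_x,n_x)_{x\in\Z}$ of non-negative integers with finite support. Let $\Xi$ be the set of configurations. The functions $\Phi_\xi=\prod_x\psi_{m_x}(r_x)H_{n_x}(p_x)$ form an orthonormal basis of the centered functions. We identify a centered function $F$ with its array of coefficients $F(\xi)$. \emph{A function on $\Xi$ acts on arrays by multiplication.} For instance $\cN_x=a_x^*a_x+b_x^*b_x$ is the multiplication by $\cN_x(\xi)=n_x+\omega_{m_x}$. Put $\cN=\sum_x\cN_x$.

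Let $\cC$ be the linear span of the $\Phi_\xi$. Let $\cT$, the space of test functions, consist of the local $h$ with $\|\cN^kh\|<\infty$ for all $k\ge 0$. It contains $\cC$. It also contains the algebra $\cP$ of smooth local functions all of whose derivatives grow at most polynomially. For $h$ depending on a fixed finite set of sites, \eqref{ab} and \eqref{bb} give $\|Ah\|+\|Sh\|\le C\|\cN^2h\|$. So weak equations tested on $\cC$ extend to $\cT$. Since $b\psi_m$ and $b^*\psi_m$ lie in the domain of $b$, we have $\|\cN^{1/2}Lf\|<\infty$ for $f\in\cC$. Summation by parts in \eqref{cons} gives, for $h\in\cT$,
\begin{equation}\label{moment}
\sum_xx\<c_x^\alpha,Lh\>=\sum_xx\<c_x^\alpha,Ah\>=-\sum_x\<j_x^\alpha,h\>.
\end{equation}
By independence, if the $h_x$ are centered and depend on a fixed finite set of sites,
\begin{equation}\label{indep}
\Big\|\sum_x\tau_xh_x\Big\|^2\le C\sum_x\|h_x\|^2 .
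\end{equation}

\subsubsection{Translation invariant arrays}
Let $\Xi_0$ be the set of configurations whose leftmost site is $0$. Let $\cH$ be the Hilbert space of translation invariant arrays with $\|u\|_*^2=\sum_{\Xi_0}u(\xi)^2<\infty$. A centered local $h\in L^2$ defines $[h]=\sum_x\tau_xh\in\cH$, and
$$\<u,h\>:=\sum_{\xi\in\Xi} u(\xi)h(\xi)=\<u,[h]\>_* .$$
We set $\<u,1\>=0$. The operators $Z_x=(\sqrt{\gamma_1/2}\,(\sigma_x-1),\sqrt{\gamma_2}\,Y_x)$ act on arbitrary arrays, by finite blocks. For $u\in\cH$ put $\cD(u)=\sum_{\xi\in\Xi}|Z_0u(\xi)|^2$, and write $\cD(u,v)$ for the bilinear form. Then $\cD(u,[h])=-\<u,Sh\>$ for $h\in\cC$, and as in \eqref{odd}
\begin{equation}\label{oddH}
\|u^-\|_*^2\le\sum_{\xi:\,n_0\text{ odd}}u(\xi)^2\le C\cD(u).
\end{equation}

\subsection{Finite chains and the Green--Kubo formula}
The \emph{periodic chain} is obtained by taking $x\in\Z/N\Z$, $N\ge3$, in the formulas above. The \emph{open chain} has variables $p_1,\dots,p_N$ and $r_2,\dots,r_N$. One deletes from $A$, $S$ and $c_1^e$ the terms which contain other variables, and adds Langevin thermostats at temperatures $1+\delta$ and $1$. Its generator is
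$$L_N^\delta=A+S+\big((1+\delta)\partial_{p_1}^2-p_1\partial_{p_1}\big)+\big(\partial_{p_N}^2-p_N\partial_{p_N}\big).$$
Between two flips both processes solve stochastic equations with Lipschitz coefficients. Write $L_N$ for the periodic generator or for $L_N^0$, and $H$ for the total energy. In both cases $\mu$ is stationary. The Dirichlet form $\cE$ of $L_N$ is $D_N(F)+\gamma_2\|Y_NF\|^2$ in the periodic case, and $D_N(F)+\|a_1F\|^2+\|a_NF\|^2$ in the open case. The next lemma is proved in subsection \ref{pfcore}.
\begin{Lemma}\label{core}
On centered functions, $\cC$ is a core for $L_N$ and for $L_N^*$. Let $F,k,h\in L^2(\mu)$, with $F$ centered and $h=0$ in the periodic case. If $-\<F,L_N\Psi\>=\<k,\Psi\>+\<h,a_1\Psi\>$ for all $\Psi\in\cC$, then $\cE(F)=\<k,F\>+\<h,a_1F\><\infty$. The same holds with $L_N^*$.
\end{Lemma}
On the periodic chain put $J_N=\sum_xj_x^e$ and
\begin{equation}\label{GK}
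\kappa_N(\lambda)=\gamma_2+\frac1N\int_0^\infty e^{-\lambda t}\<J_N,e^{tL_N}J_N\>\,dt,\qquad
\kappa=\lim_{\lambda\downarrow0}\lim_{N\to\infty}\kappa_N(\lambda).
\end{equation}
This is the Green--Kubo formula, the term $\gamma_2$ being the conductivity of the noise. The limits exist by proposition \ref{corrector}.

Let $v$ be $(\lambda-L_N)^{-1}J_N$ or $(\lambda-L_N^*)^{-1}J_N$. Up to sign these are exchanged by $p\to-p$. As $J_N$ is odd and $\|J_N\|^2\le CN$, lemma \ref{core} and \eqref{odd} give
\begin{equation}\label{ring1}
\lambda\|v\|^2+\cE(v)=\<v,J_N\>=N(\kappa_N(\lambda)-\gamma_2)\le CN .
\end{equation}
For $M\le N/2$ let $v_M$ be the conditional expectation of $v$ given the sites of $\Lambda_M$. A configuration supported in $\Lambda_M$ has $N$ distinct translates, at most $M$ of which are supported in $\Lambda_M$. Since $v$ is translation invariant,
\begin{equation}\label{ring2}
\|v_M\|^2\le\frac MN\|v\|^2,\qquad D_M(v_M)\le\frac MN\cE(v).
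\end{equation}

\section{Main result}
\subsection{The local Fourier law}
\begin{Definition}\label{adm}
Let $U_N$ be centered functions of the sites of $\Lambda_N$, given along a sequence $N\to\infty$. We call them \emph{nearly stationary} if
$$\text{(i) }\|U_N\|^2\le CN,\qquad\text{(ii) }D_N(U_N)\le C/N,\qquad\text{(iii) }|\<U_N,L\Psi\>|\le CN^{-3/2}\|\Psi\|,$$
where (iii) is required for all $\Psi\in\cC$ depending on the sites $3,\dots,N-2$.
\end{Definition}
One should think of $1+\delta U_N$ as the density of a state whose temperature varies by $\delta$ over $N$ sites, and which changes only on the time scale $N^2$.
\begin{Theorem}\label{main}
Every nearly stationary sequence has a subsequence for which there are $\theta_r,\theta_e\in L^2(0,1)$ with the following properties. For all $\varphi\in C_c^\infty(0,1)$ and all local $h\in L^2(\mu)$,
\begin{align}
\frac1N\sum_x\varphi(x/N)\<U_N,\tau_xh\>&\longrightarrow\sum_{\alpha\in\{r,e\}}\<[c_0^\alpha],h\>\int_0^1\varphi\,\theta_\alpha,\label{le}\\
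\sum_x\varphi(x/N)\<U_N,j^r_x\>&\longrightarrow\frac1\Gamma\int_0^1\varphi'\,\theta_r,\label{fr}\\
\sum_x\varphi(x/N)\<U_N,j^e_x\>&\longrightarrow(\kappa-\gamma_2)\int_0^1\varphi'\,\theta_e.\label{fe}
\end{align}
\end{Theorem}
For $h=p_0^2$ the limit in \eqref{le} is $\int\varphi\theta_e$, and for $h=V'(r_0)$ it is $\int\varphi\theta_r$. Thus $\theta_e$ and $\theta_r$ are the profiles of temperature and tension, and \eqref{fe} says that the heat current is proportional to the temperature gradient.

The theorem rests on three statements, proved in subsection \ref{pfmain}. Define the \emph{position} and the \emph{size} of a configuration by
\begin{equation}
X(\xi)=\log\sum_xe^{x}\cN_x(\xi),\qquad R(\xi)=X(\xi)+\log\sum_xe^{-x}\cN_x(\xi).
\end{equation}
Then $X(\tau_y\xi)=X(\xi)+y$ and $R$ is translation invariant. The support of $\xi$ lies in $[X-R-C,X+C]$, and $\cN_x(\xi)^2\le e^{R(\xi)}$. So each set $\{R\le\ell\}$ is finite up to translations. Fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

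\begin{Proposition}\label{position}
Let $\varphi$ be smooth and supported in $[4\epsilon,1-4\epsilon]$, and let $\phi=\varphi(X/N)\chi(R/(\epsilon N))$. For $N$ large, $\phi$ vanishes outside finitely many configurations, all supported in $[3,N-2]$. For all centered $F,G\in L^2(\mu)$ depending on the sites of $\Lambda_N$,
\begin{equation}\label{key}
\big|\<F,L(\phi G)\>-\<G,L^*(\phi F)\>\big|\le\frac CN\Big(\|F\|\,D_N(G)^{1/2}+D_N(F)^{1/2}\|G\|\Big).
\end{equation}
\end{Proposition}
This is the estimate satisfied by an ordinary cutoff $\varphi(x/N)$ and the operators $\nabla(a+E)\nabla$ of \cite{Owh03}.

\begin{Proposition}\label{corrector}
For $0<\lambda\le1$ there is a unique $u_\lambda\in\cH$ with $\cD(u_\lambda)<\infty$ and
\begin{equation}\label{res}
\<u_\lambda,(\lambda-L^*)h\>=\<[j^e_0],h\>,\qquad h\in\cT .
\end{equation}
It has the following properties.
\begin{enumerate}
\item[(a)] $\lim_N\kappa_N(\lambda)=\gamma_2+\<u_\lambda,j_0^e\>$, and $\<u_\lambda,j_0^r\>=0$.
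\item[(b)] As $\ell\to\infty$, $\chi(R/\ell)u_\lambda\to u_\lambda$ for the norm $\|\cdot\|_*+\cD^{1/2}$.
\item[(c)] As $\lambda,\lambda'\to0$, $\lambda\|u_\lambda\|_*^2\to0$ and $\cD(u_\lambda-u_{\lambda'})\to0$.
\item[(d)] The limit $\kappa$ exists and $\gamma_2<\kappa<\infty$.
\end{enumerate}
\end{Proposition}

\begin{Lemma}\label{ergodic}
Let $\theta\in\cH$ satisfy $\<\theta,Ah\>=\<\theta,\sigma_0h-h\>=0$ for all $h\in\cC$. Then $\theta$ is a linear combination of $[c_0^r]$ and $[c_0^e]$.
\end{Lemma}

\subsubsection{Proof of theorem \ref{main}}
\paragraph{Local equilibrium.} Define $\theta^N(y)\in\c H$ by $\theta^N(y)(\xi)=U_N(\tau_{\lfloor Ny\rfloor}\xi)$ for $\xi\in\Xi_0$. By (i), $\theta^N$ is bounded in $L^2((0,1);\cH)$, and we extract a weak limit $\theta$. The left side of \eqref{le} then converges to $\int\varphi(y)\<\theta(y),h\>dy$. This is clear for $h\in\cC$, and it extends to all local $h$ by (i) and \eqref{indep}.

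Let $h\in\cC$ and $\Psi=\sum_x\varphi(x/N)\tau_xh$, so that $\|\Psi\|^2+D_N(\Psi)\le CN$. By (iii) and (ii), $\<U_N,L\Psi\>$ and $\<U_N,S\Psi\>$ are bounded. By \eqref{odd} and the Cauchy--Schwarz inequality, so is $\sum_x\varphi(x/N)\<U_N,\tau_x(\sigma_0h-h)\>$. Dividing by $N$, we see that almost every $\theta(y)$ satisfies the assumptions of lemma \ref{ergodic}. Hence $\theta=\theta_r[c_0^r]+\theta_e[c_0^e]$, which is \eqref{le}.

Next apply (iii) to $\Psi=\sum_x\varphi(x/N)p_x$. By \eqref{bracket},
$$\Gamma\sum_x\varphi(x/N)\<U_N,j_x^r\>=\sum_x\big(\varphi(x/N)-\varphi((x-1)/N)\big)\<U_N,V'(r_x)\>+O(1/N),$$
and \eqref{fr} follows from \eqref{le}.

\paragraph{An expansion.} Take $\phi$ as in proposition \ref{position}, with $\epsilon$ small enough for the given $\varphi$. If $h$ is local and centered and $\|\cN^{1/2}h\|<\infty$, then in $L^2(\mu)$
\begin{equation}\label{taylor}
\phi\,[h]=\sum_x\varphi(x/N)\tau_xh+\frac1N\sum_x\varphi'(x/N)\tau_x(Xh)+O(N^{-3/2}).
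\end{equation}
Indeed $\phi\,\tau_xh=\tau_x\big(\varphi((x+X)/N)\chi(R/(\epsilon N))h\big)$. By Taylor's formula the error in the $x$-th term has norm at most $CN^{-2}\|(X^2+R^2)h\|$. This is finite, because $|X|+|R|\le C\log(2+\cN)$ on configurations supported in a fixed finite set. Only $O(N)$ terms are non-zero, so \eqref{indep} gives \eqref{taylor}.

\paragraph{The heat current.} For $u\in\cH$ with $\cD(u)<\infty$ put
$$\cR_N(u)=\<U_N,L(\phi u)\>-\<u,L^*(\phi U_N)\>.$$
This is unchanged if $u$ is replaced by its restriction $G$ to the configurations supported in $\Lambda_N$. Since $\|G\|^2\le N\|u\|_*^2$ and $D_N(G)\le N\cD(u)$, the estimate \eqref{key} and definition \ref{adm} give
\begin{equation}\label{Rbound}
|\cR_N(u)|\le C\big(\cD(u)^{1/2}+N^{-1}\|u\|_*\big),\qquad|\<U_N,L(\phi u)\>|\le CN^{-1}\|u\|_* .
\end{equation}
We evaluate the linear form $\cR_N$ at two points.

First take $u=u_\lambda$ with $\lambda=N^{-2}$. Then $N^{-1}\|u_\lambda\|_*\to0$ by proposition \ref{corrector}(c). By \eqref{res},
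$$-\<u_\lambda,L^*(\phi U_N)\>=\<U_N,\phi[j_0^e]\>-\lambda\<U_N,\phi u_\lambda\>,$$
and the last term is $O(N^{-1}\|u_\lambda\|_*)$. By \eqref{taylor}, $\phi[j_0^e]-\sum_x\varphi(x/N)j_x^e$ has norm $O(N^{-1/2})$. It is odd, and $\|U_N^-\|\le CN^{-1/2}$. Therefore
\begin{equation}\label{R1}
\cR_N(u_{N^{-2}})=\sum_x\varphi(x/N)\<U_N,j_x^e\>+o(1).
\end{equation}

Next take $u=[f]$ with $f\in\cC$ fixed. Then $\cR_N([f])=-\<U_N,\phi[Lf]\>+o(1)$. Apply \eqref{taylor} to $h=Lf$. The first term contributes $O(1/N)$ by (iii), and the limit of the second is given by \eqref{le}. Thus
$$\cR_N([f])\longrightarrow\sum_\alpha K_\alpha(f)\int\varphi'\theta_\alpha,\qquad K_\alpha(f)=-\sum_x\<Xc_x^\alpha,Lf\>.$$
Now $Xc_x^\alpha=xc_x^\alpha+\tau_xk^\alpha$, where $k^\alpha=Xc_0^\alpha$ is an even element of $\cT$. By \eqref{moment},
$$K_\alpha(f)=\<[f],j_0^\alpha\>-\<[f],L^*k^\alpha\>.$$

We compare the two evaluations by means of \eqref{Rbound}:
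\begin{equation}\label{compare}
\limsup_{N\to\infty}\Big|\sum_x\varphi(x/N)\<U_N,j_x^e\>-\sum_\alpha K_\alpha(f)\int\varphi'\theta_\alpha\Big|\le C\limsup_{\lambda\to0}\cD(u_\lambda-[f])^{1/2}.
\end{equation}
The constant does not depend on $f$. Choose $[f]=\chi(R/\ell)u_{\lambda'}$, let $\ell\to\infty$, and then let $\lambda'\to0$. The right side of \eqref{compare} tends to $0$ by (b) and (c). By \eqref{res} and the parity of $k^\alpha$, the limit of $K_\alpha(f)$ as $\ell\to\infty$ is $\<u_{\lambda'},j_0^\alpha\>-\lambda'\<u_{\lambda'},k^\alpha\>$. As $\lambda'\to0$ this tends to $\kappa-\gamma_2$ for $\alpha=e$ and to $0$ for $\alpha=r$. This proves \eqref{fe}.\qed

\subsection{Diffusive Poincar\'e inequalities}
On the time scale $N^2$, the bound (i) of definition \ref{adm} comes for free. At infinite time it will follow from the next proposition, proved in subsection \ref{pfpoinc}.
\begin{Proposition}\label{poinc}
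Assume $\gamma_2>0$. On the periodic chain, for $F$ in the domain of $L_N^*$,
\begin{equation}\label{poinc1}
\Big\|F-\E_\mu\big[F\,\big|\,H,\textstyle\sum_xr_x\big]\Big\|\le CN\big(\cE(F)^{1/2}+\|(L_N^*F)^-\|\big).
\end{equation}
On the open chain, for centered $F\in L^2(\mu)$,
\begin{equation}\label{poinc2}
\|F\|\le CN\Big(\cE(F)^{1/2}+\sup_g|\<F,L_Ng\>|/\|g\|\Big),
\end{equation}
where $g$ ranges over the non-zero elements of $\cP$ which are linear in $p$.
\end{Proposition}

\section{Application}
\subsection{Periodization of the chain}
\subsubsection{The main theorem}
\begin{Theorem}\label{thper}
Let $\lambda_N>0$ tend to $0$. If $\gamma_2=0$, assume that $\inf_NN^2\lambda_N>0$. Then $\kappa_N(\lambda_N)\to\kappa$. If $\gamma_2>0$, the limit $\kappa_N^{\rm per}=\lim_{\lambda\downarrow0}\kappa_N(\lambda)$ exists and
$$\lim_{N\to\infty}\kappa_N^{\rm per}=\kappa .$$
\end{Theorem}

\subsubsection{Proof}
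Let $v=(\lambda-L_N^*)^{-1}J_N$ with $\lambda\le1$. If $\lambda\ge cN^{-2}$, then \eqref{ring1} gives $\|v\|^2\le CN^3$. If $\gamma_2>0$, the same bound holds for every $\lambda$ by \eqref{poinc1}. Indeed $v$, like $J_N$, is orthogonal to the functions of the two conserved quantities, and $(L_N^*v)^-=\lambda v^--J_N$ has norm $O(\sqrt N)$. In that case the resolvent identity gives $|\kappa_N(\lambda)-\kappa_N(\lambda')|\le CN^2|\lambda-\lambda'|$. So $\kappa_N^{\rm per}$ exists, and the second assertion follows from the first with $\lambda_N=N^{-3}$.

Take $\lambda=\lambda_N$, and let $M$ be the integer part of $\min(N/2,\lambda^{-1/2})$. By the preceding bound and \eqref{ring1}, $\|v\|^2\le CNM^2$. Put
$$U=\frac1M\Big(\sum_{x=1}^Mxc_x^e-v_M\Big).$$
By \eqref{ring2}, $\|U\|^2\le CM$ and $D_M(U)\le C/M$. If $\Psi\in\cC$ depends on the sites $3,\dots,M-2$, then \eqref{moment} gives
$$|\<U,L\Psi\>|=\lambda M^{-1}|\<v_M,\Psi\>|\le CM^{-3/2}\|\Psi\| .$$
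So $U$ is nearly stationary on $\Lambda_M$, and theorem \ref{main} applies along a subsequence of any subsequence. Since $\<U,p_x^2\>-x/M$ does not depend on $x$, we have $\theta_e'=1$. By parity and \eqref{ring1}, $\<U,j_x^e\>=-(\kappa_N(\lambda_N)-\gamma_2)/M$ for $1\le x<M$. Hence \eqref{fe} reads $(\kappa_N(\lambda_N)-\gamma_2)\int\varphi\to(\kappa-\gamma_2)\int\varphi$.\qed

\subsection{Relaxation towards equilibrium}
On the periodic chain, for smooth $\varphi=(\varphi_r,\varphi_e):\R/\Z\to\R^2$, consider the fluctuation field
$$\cY_N(\varphi)=N^{-1/2}\sum_x\big(\varphi_r(x/N)c_x^r+\varphi_e(x/N)c_x^e\big).$$
Let $\mathsf C$ be the covariance matrix of $(c_0^r,c_0^e)$ and let $\mathsf K=\operatorname{diag}(1/\Gamma,\kappa)$. The linearized macroscopic equations for the profile $\pi$ of stretch and energy are
\begin{equation}\label{heat}
\partial_t\pi=\mathsf K\,\partial_y^2\theta,\qquad\pi=\mathsf C\theta .
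\end{equation}
Write $\varphi^t$ for the solution of the dual system $\partial_t\varphi^t=\mathsf C^{-1}\mathsf K\,\partial_y^2\varphi^t$ with $\varphi^0=\varphi$.

\subsubsection{The main theorem}
\begin{Theorem}\label{thheat}
For all $t\ge0$ and all smooth $\varphi$,
$$\lim_{N\to\infty}\big\|e^{tN^2L_N}\cY_N(\varphi)-\cY_N(\varphi^t)\big\|=0 .$$
\end{Theorem}
In particular the equilibrium space-time covariances of stretch and energy converge, under diffusive scaling, to solutions of \eqref{heat}. The mean of the fluctuation field follows \eqref{heat} for any initial laws whose densities are bounded in $L^2(\mu)$. The theorem includes the velocity flip model $\gamma_2=0$ of \cite{BO11}.

\subsubsection{Proof}
Let $F_N$ be any centered functions bounded in $L^2(\mu)$, and put $\pi^N(t,\varphi)=\<F_N,e^{tN^2L_N}\cY_N(\varphi)\>$. Along a subsequence, $\pi^N(0,\varphi)\to\int\varphi\cdot\pi_0$ for all $\varphi$, with $\pi_0\in L^2$. It suffices to show that then $\pi^N(t,\varphi)\to\int\varphi^t\cdot\pi_0$, since we may take for $F_N$ the difference in the statement.

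By \eqref{cons},
\begin{equation}\label{LY}
N^2L_N\cY_N(\varphi)=N^{1/2}\sum_{x,\alpha}\big(\varphi_\alpha'(\tfrac xN)+O(\tfrac1N)\big)j_x^\alpha+\frac{\gamma_2}{N^{1/2}}\sum_x\big(\varphi_e''(\tfrac xN)+O(\tfrac1N)\big)(p_x^2-1).
\end{equation}
Put $F^t=e^{tN^2L_N^*}F_N$. By \eqref{odd}, $|\partial_t\pi^N(t,\varphi)|\le CN\cE(F^t)^{1/2}+C$, and $\int_0^\infty N^2\cE(F^t)dt\le C$. So the bounded functions $\pi^N(\cdot,\varphi)$ are equicontinuous, and we only need the limit of their Laplace transforms.

Fix $s>0$ and put $U=\sqrt N(s-N^2L_N^*)^{-1}F_N$. Then $s\|U\|^2+N^2\cE(U)\le CN$ and $\|L_N^*U\|\le CN^{-3/2}$. So $U$ is nearly stationary, wherever the ring is cut open. Using two cuts and a partition of unity, we obtain \eqref{le}--\eqref{fe} along a subsequence for all smooth $\varphi$ on $\R/\Z$. The Laplace transform of $\pi^N(\cdot,\varphi)$ is $N^{-1/2}\<U,\cY_N(\varphi)\>$, and it converges to $\int\varphi\cdot\mathsf C\theta$. Pair the equation of $U$ with $N^{-1/2}\cY_N(\varphi)$ and use \eqref{LY}. The $O(1/N)$ terms are negligible by (i), (ii) and \eqref{odd}, and we get
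$$s\int\varphi\cdot\mathsf C\theta-\int\varphi\cdot\pi_0=\int\varphi''\cdot\mathsf K\theta .$$
This is the Laplace transform of \eqref{heat}, and it determines each Fourier coefficient of $\theta$.\qed

\subsection{The chain between two thermostats}
\subsubsection{The stationary state}
Here $\gamma_2>0$. The following is proved in subsection \ref{pfness}.
\begin{Proposition}\label{ness}
For each $N\ge3$ and all sufficiently small $|\delta|$, the open chain has a unique stationary law $\mu_N^\delta$. Its density with respect to $\mu$ is $1+\delta U_N+O(\delta^2)$ in $L^2(\mu)$, for fixed $N$, where $U_N$ is centered and
\begin{equation}\label{UN}
-\<U_N,L_N\Psi\>=\<p_1,a_1\Psi\>=\<p_1^2-1,\Psi\>,\qquad\Psi\in\cT .
\end{equation}
\end{Proposition}
The energy current through the bond $(x,x+1)$ is $j_x^e+\gamma_2(p_x^2-p_{x+1}^2)$. Its stationary mean does not depend on $x$, and we put
$$\kappa_N^{\rm open}=\lim_{\delta\to0}\frac N\delta\,\mu_N^\delta\big(j_x^e+\gamma_2(p_x^2-p_{x+1}^2)\big),\qquad
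\vartheta_N(x)=\lim_{\delta\to0}\frac{\mu_N^\delta(p_x^2)-1}\delta .$$

\subsubsection{The main theorem}
\begin{Theorem}\label{thopen}
If $\gamma_2>0$, then
$$\lim_{N\to\infty}\kappa_N^{\rm open}=\kappa,\qquad\lim_{N\to\infty}\max_{1\le x\le N}\big|\vartheta_N(x)-(1-x/N)\big|=0 .$$
\end{Theorem}

\subsubsection{Proof}
Write $U=U_N$ and $I=\kappa_N^{\rm open}/N$. Then $\vartheta_N(x)=\<U,p_x^2\>$. Testing \eqref{UN} with the local energies gives, for $1\le x<N$,
\begin{equation}\label{current}
I=\<U,j_x^e\>+\gamma_2\big(\vartheta_N(x)-\vartheta_N(x+1)\big)=1-\vartheta_N(1)=\vartheta_N(N).
\end{equation}
By lemma \ref{core}, $\cE(U)=\<p_1,a_1U\>=1-I$. Expanding the square, we can rewrite this as
\begin{equation}\label{entropy}
D_N(U)+\|a_1U-p_1\|^2+\|a_NU\|^2=I .
\end{equation}
Since $Y_x(p_xp_{x+1})=p_x^2-p_{x+1}^2$, we also have
\begin{equation}\label{holder}
|\vartheta_N(x)-\vartheta_N(x+1)|\le\|Y_xU\| .
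\end{equation}
Sum \eqref{current} over $x$ and use \eqref{odd}, \eqref{holder} and \eqref{entropy}. This gives $(N-1)I\le C\sqrt{ND_N(U)}\le C\sqrt{NI}$. So $0\le I\le C/N$, and (ii) of definition \ref{adm} holds. In (iii) the left side vanishes by \eqref{UN}.

To check (i), let $W=\sum_x\frac{N-x}{N-1}c_x^e$. Then $a_1W=p_1$, $a_NW=0$ and $D_N(W)\le C/N$, so $\cE(U-W)\le C/N$ by \eqref{entropy}. Also $AW=-(N-1)^{-1}\sum_xj_x^e$. For $g$ linear in $p$, parity gives
$$|\<U-W,L_Ng\>|=|\<AW,g\>|\le CN^{-1/2}\|g\| .$$
By \eqref{poinc2}, $\|U-W\|^2\le CN$, and (i) follows.

By \eqref{holder} and (ii), $|\vartheta_N(x)-\vartheta_N(x')|^2\le C|x-x'|/N$. From any subsequence we can therefore extract one along which theorem \ref{main} holds, $NI$ converges to some $k$, and the rescaled profile $\vartheta_N$ converges uniformly. Its limit is $\theta_e$ by \eqref{le}, and $\theta_e(0)=1$, $\theta_e(1)=0$ by \eqref{current}. Multiply \eqref{current} by $\varphi(x/N)$, sum, and use \eqref{fe}:
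$$k\int\varphi=(\kappa-\gamma_2)\int\varphi'\theta_e+\gamma_2\int\varphi'\theta_e .$$
Thus $-\kappa\theta_e'=k$. Hence $\theta_e(y)=1-y$ and $k=\kappa$.\qed

\section{Proofs}
\subsection{Main results}\label{pfmain}
\subsubsection{Proof of proposition \ref{position}}
Call a weight a positive sequence with $e^{-1}\le w_{x+1}/w_x\le e$. Put $\cN_w=\sum_xw_x\cN_x$ and $X_w=\log\cN_w$. The functions $X$ and $R$ are linear combinations of two such $X_w$. Write $A(\xi,\xi')=\<\Phi_\xi,A\Phi_{\xi'}\>$. For a function $\phi$ on $\Xi$, the commutator $[A,\phi]$ is the matrix $A(\xi,\xi')(\phi(\xi')-\phi(\xi))$.

\begin{Lemma}\label{comm}
Let $Q_1,\dots,Q_k$ be linear combinations of functions $X_w$, let $\Theta\in C_c^\infty(\R^k)$, and let $\phi=\Theta(Q_1/\ell,\dots,Q_k/\ell)$. Then for $F\in\ell^2(\Xi)$,
$$\|[A,\phi]F\|^2+\sum_x\|[Z_x,\phi]F\|^2\le C\ell^{-2}\|F\|^2 .$$
The same holds on the finite chains with $w\equiv1$.
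\end{Lemma}
\begin{proof}
We have $[a^*a,a^*]=a^*$. By polarization of \eqref{bb}, $[b^*b,b]=-V''b$ as bilinear forms on the span of the $\psi_m$. Hence, as forms on $\cC$,
$$[\cN_w,a_x^*b_y]=a_x^*\big(w_x-w_yV''(r_y)\big)b_y .$$
By \eqref{ab}, $A$ is a signed sum of terms $a_x^*b_y$ with $y\in\{x,x+1\}$ and of their adjoints. Since $V''$ is bounded, the Cauchy--Schwarz inequality gives
$$|\<f,[\cN_w,A]g\>|\le C\|\cN_w^{1/2}f\|\,\|\cN_w^{1/2}g\|,\qquad f,g\in\cC .$$
Put $t=X_w(\xi)-X_w(\xi')$. The last inequality says that the matrix
$$B=\cN_w^{-1/2}[\cN_w,A]\,\cN_w^{-1/2},\qquad B(\xi,\xi')=2\sinh(t/2)\,A(\xi,\xi'),$$
is bounded on $\ell^2(\Xi)$. The function $t/(2\sinh(t/2))$ is in the Schwartz class, so it equals $\int e^{ist}m(s)ds$ with $m\in L^1(\R)$. Comparing entries,
$$[X_w,A]=\int_\R m(s)\,e^{isX_w}Be^{-isX_w}\,ds .$$
So $[X_w,A]$ is bounded. For $Q=\sum_is_iQ_i/\ell$ we have, again entry by entry,
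$$[A,e^{iQ}]=i\int_0^1e^{i(1-z)Q}[A,Q]\,e^{izQ}\,dz ,$$
and this has norm at most $C|s|/\ell$. Fourier inversion for $\Theta$ gives the bound on $[A,\phi]$.

The flips are diagonal, so they commute with $\phi$. By \eqref{ab}, $Y_x$ moves one unit between $n_x$ and $n_{x+1}$. Its matrix has at most two entries in each row and column, each bounded by $n_x+n_{x+1}$. Such a move changes $\cN_w$ by $|w_x-w_{x+1}|$, and by a factor between $e^{-1}$ and $e$. It therefore changes $X_w$ by at most $Cw_x/\cN_w(\xi)$. Since $\sum_xw_x(n_x+n_{x+1})\le C\cN_w(\xi)$, we obtain for every $\xi$
\begin{equation}\label{Ycomm}
\sum_x\sum_{\xi'}Y_x(\xi',\xi)^2\big(\phi(\xi')-\phi(\xi)\big)^2\le C\ell^{-2}.
\end{equation}
The bound on the commutators with $Z_x$ follows.
\end{proof}

The assertion on the support in proposition \ref{position} follows from the remarks after the definition of $X$ and $R$. The quantity in \eqref{key} is equal to
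$$\<F,[A,\phi]G\>+\sum_{x=1}^{N-1}\Big(\<[Z_x,\phi]F,Z_xG\>-\<Z_xF,[Z_x,\phi]G\>\Big).$$
The sum is bounded as required by lemma \ref{comm} with $\ell=N$. Since $[A,\phi]$ changes parity, the first term is at most $CN^{-1}(\|F^+\|\|G^-\|+\|F^-\|\|G^+\|)$. We conclude by \eqref{odd}.\qed

\subsubsection{Proof of lemma \ref{core}}\label{pfcore}
Put $\phi_\ell=\chi(\ell^{-1}\log\cN)$. On a finite chain it has finite support, and it commutes with the $Z_x$ and the $a_x^*a_x$. Taking $\Psi=\phi_\ell^2F$ and using the antisymmetry of $A$, we get
$$\cE(\phi_\ell F)=\tfrac12\<F,[A,\phi_\ell^2]F\>+\<k,\phi_\ell^2F\>+\<h,a_1\phi_\ell^2F\>.$$
The first term on the right tends to $0$ by lemma \ref{comm}, and the last is at most $\|h\|\cE(\phi_\ell F)^{1/2}$. So $\cE(F)<\infty$, and the identity follows by dominated convergence.

With $k=-F$ and $h=0$ the identity forces $F=0$. So $(1-L_N)\cC$ is dense in the centered functions. Finally $\cC$ lies in the domain of the generator, since the smooth compactly supported functions $\chi(H/\ell)\Psi$ converge to $\Psi\in\cC$ in graph norm. Hence $\cC$ is a core. Changing $A$ into $-A$ gives the statements for $L_N^*$.\qed

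\subsubsection{Proof of proposition \ref{corrector}}
\paragraph{Existence.} Fix $\lambda$ and let $v=(\lambda-L_N)^{-1}J_N$ on the periodic chain. By \eqref{ring1} and \eqref{ring2}, along a subsequence of any subsequence, $v_M$ converges weakly for every $M$. The limits are the restrictions of a translation invariant array $u$ which solves \eqref{res}. Dividing \eqref{ring2} by $M$ and letting $N$, then $M$, tend to infinity, we get
\begin{equation}\label{apriori}
\lambda\|u\|_*^2+\cD(u)\le C .
\end{equation}
Along the same subsequence, $\kappa_N(\lambda)-\gamma_2=\<v,j_0^e\>\to\<u,j_0^e\>$.

\paragraph{Cutoffs in $\cH$.} Put $\chi_\ell=\chi(R/\ell)$. It maps $\cH$ into a finite dimensional subspace of $\{[f]:f\in\cC\}$. By \eqref{Ycomm} and translation invariance, $\sum_\xi|[Z_0,\chi_\ell]u(\xi)|^2\le C\ell^{-2}\|u\|_*^2$. So $\chi_\ell u\to u$ for the norm $\|\cdot\|_*+\cD^{1/2}$ whenever $\cD(u)<\infty$. This gives (b). With the convention $A[f]=[Af]$ we also have
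\begin{equation}\label{antisym}
\big|\<u,A\chi_\ell u'\>_*+\<u',A\chi_\ell u\>_*\big|\le C\ell^{-1}\|u\|_*\|u'\|_*,\qquad u,u'\in\cH .
\end{equation}
To see this, let $u=[f]$ and $u'=[g]$ with $f,g\in\cC$, and put $f_n=\sum_{x=1}^n\tau_xf$ and $g_n=\sum_{x=1}^n\tau_xg$. The left side of \eqref{antisym} is the limit of $n^{-1}|\<f_n,[A,\chi_\ell]g_n\>|$, and $n^{-1}\|f_n\|^2\to\|u\|_*^2$. So lemma \ref{comm} applies. The general case follows by density.

\paragraph{Uniqueness.} Let $u$ and $u'$ be solutions with finite $\cD$, for the parameters $\lambda$ and $\lambda'$. Test the equation of $u$ with $[h]=\chi_\ell u'^+$, test that of $u'$ with $[h]=\chi_\ell u^-$, and add. The terms containing $A$ are $\<u^-,A\chi_\ell u'^+\>_*+\<u'^+,A\chi_\ell u^-\>_*$, and they disappear as $\ell\to\infty$ by \eqref{antisym}. As $j_0^e$ is odd, there remains
\begin{equation}\label{twolambda}
\lambda\<u^+,u'^+\>_*+\lambda'\<u^-,u'^-\>_*+\cD(u,u')=\<u,j_0^e\>.
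\end{equation}
For $\lambda=\lambda'$, apply this to the four ordered pairs formed from $u$ and $u'$. It gives $\lambda\|u-u'\|_*^2+\cD(u-u')=0$. This proves uniqueness, and with it the first part of (a). For the second part, take $h=p_0$ in \eqref{res}. By \eqref{bracket}, $(\lambda+\Gamma)\<u_\lambda,p_0\>=-\mu(V')=0$.

\paragraph{The limit $\lambda\to0$.} We argue as in \cite{BLLO09}, \cite{BO11}. By \eqref{apriori} and \eqref{oddH}, $Z_0u_\lambda$ is bounded in $\ell^2$, $u_\lambda^-$ is bounded in $\cH$, and $\lambda\|u_\lambda\|_*\to0$. Let $(\zeta,s)$ and $(\zeta',s')$ be two weak limit points of $(Z_0u_\lambda,\<u_\lambda,j_0^e\>)$. In \eqref{twolambda} let $\lambda\to0$ along the first sequence, and then $\lambda'\to0$ along the second. We get $\<\zeta,\zeta'\>_{\ell^2}=s$. The two sequences are arbitrary, so also $\|\zeta\|^2=s$ and $\|\zeta'\|^2=s'=\<\zeta,\zeta'\>$. Hence $\zeta=\zeta'$ and $s=s'$. By \eqref{twolambda} with $u'=u$,
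$$\lambda\|u_\lambda\|_*^2+\cD(u_\lambda)=\<u_\lambda,j_0^e\>\longrightarrow s=\|\zeta\|^2 .$$
So $Z_0u_\lambda$ converges strongly and $\lambda\|u_\lambda\|_*^2\to0$. This proves (c), and $\kappa-\gamma_2=\lim\cD(u_\lambda)<\infty$.

\paragraph{Positivity.} Let $k=p_0p_1/V''(r_1)$ and $h=A_1k-A_0k$. Both belong to $\cP$. The function $A_1k$ is odd in $p_0$, and so is $A_xA_1k$ for $x\ne0$. Likewise $A_xA_0k$ is odd in $p_1$ for $x\ne1$. By \eqref{bracket},
$$Ah=[A_0,A_1]k+h'=p_0^2-p_1^2+h',$$
where $h'$ is a finite sum of functions each of which is odd in some $p_x$. The same is true of $h$ and $Sh$. By \eqref{moment}, $\<[j_0^e],h\>=-\sum_xx\<c_x^e,p_0^2-p_1^2\>=1$. On the other hand $\<u_\lambda,p_0^2-p_1^2\>=0$ by translation invariance. So \eqref{res} and \eqref{oddH} give $1\le C\cD(u_\lambda)^{1/2}$, which completes (d).\qed

\subsubsection{Proof of lemma \ref{ergodic}}
This is a linear version of the argument of \cite{FFL94}. The array $\theta$ is orthogonal to every function which is odd in some $p_y$. Let $h\in\cP$ be odd in $p_x$. For $y\ne x$, $A_yh$ is odd in $p_x$, so $\<\theta,A_xh\>=\<\theta,Ah\>=0$. If $h$ is even in $p_x$, then $A_xh$ is odd in $p_x$. Thus $\<\theta,A_xh\>=0$ for all $h\in\cP$ and all $x$. The algebra $\cP$ is stable under the $A_x$ and under division by $V''(r_{x+1})$. By \eqref{bracket}, $\<\theta,Y_xh\>=0$ for all $h\in\cP$.

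Hence the restriction of $\theta$ to an interval containing $x$ and $x+1$ is a radial function of $(p_x,p_{x+1})$. In particular $\theta(\xi)$ is unchanged when the labels $n_x$ are permuted and the labels $m_x$ are kept fixed. Suppose that $\xi$ has a non-zero $n_x$ and at least one other non-zero label, of either kind. Moving $n_x$ far away produces infinitely many configurations which are not translates of each other. Since $\theta\in\cH$, it follows that $\theta(\xi)=0$.

So $\theta=[f(p_0)]+\theta'$, where $\theta'$ involves only the variables $r$. As $f(p_0)+f(p_1)$ is radial, $f$ is a multiple of $p_0^2-1$. The array $[c_0^e]$ satisfies the assumptions of the lemma. After subtracting a multiple of it, we may assume $f=0$.

Now take $h=p_xh'$ with $h'$ a function of $r$. The relation $\<\theta,A_xh\>=0$ becomes $\<\theta,(b_x^*-b_{x+1}^*)h'\>=0$. So the restrictions of $\theta$ depend on $(r_x,r_{x+1})$ only through $r_x+r_{x+1}$. The same counting argument gives $\theta=[g(r_0)]$. Since $g(r_0)+g(r_1)$ is a function of $r_0+r_1$, the function $g$ is affine.\qed

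\subsubsection{Proof of proposition \ref{poinc}}\label{pfpoinc}
For the open chain put $\nu=\mu$. For the periodic chain, by lemma \ref{core} it suffices to treat $F\in\cC$. We then let $\nu$ be $\mu$ conditioned on the values of $H$ and $\sum_xr_x$. We prove the inequality for $\nu$ with a uniform constant, and \eqref{poinc1} follows by squaring and integrating. In this subsection all norms, expectations and Dirichlet forms refer to $\nu$. The inequalities \eqref{orth} and \eqref{odd} remain valid.

\paragraph{The velocities.} We claim that
\begin{equation}\label{vel}
\|F-\E[F|r]\|^2\le CN^2\cE(F).
\end{equation}
For the open chain, let $t_x^2$ be the sum of $F(\xi)^2$ over the configurations whose leftmost non-zero label $n_y$ is at $y=x$. Then $t_1\le\|a_1F\|$. The exchange $\mathsf s_x$ maps the configurations counted in $t_{x+1}$ injectively to configurations counted in $t_x$. So $t_{x+1}\le t_x+2\|Y_xF\|$ by \eqref{orth}. Hence $t_x^2\le CN\cE(F)$, and we sum over $x$.

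For the periodic chain, given $r$, the vector $p$ is uniform on a sphere. The spectral gap of the Kac walk \cite{Jan01} states that on a sphere of $\R^N$ the variance of $F$ is at most $CN^{-1}\sum_{x<y}\|F-\Pi_{xy}F\|^2$, where $\Pi_{xy}$ averages over the rotations of $(p_x,p_y)$. Now $\Pi_{xy}$ is conjugate to $\Pi_{y-1}$ by the product of the exchanges $\mathsf s_x,\dots,\mathsf s_{y-2}$. So $\|F-\Pi_{xy}F\|\le2\sum_{x\le z<y}\|Y_zF\|$ by \eqref{orth}, and \eqref{vel} follows.

\paragraph{The positions.} Put $\cU=\sum_xV(r_x)$ and $d_x=\partial_{r_x}-\partial_{r_{x+1}}$, absent variables being omitted. Write $\nabla=(d_x)_x$, $\nabla^2=(d_xd_y)_{x,y}$ and $\Delta=\sum_xd_x^2$. For a smooth function $f$ of $r$ we have $\sum_xd_xf=0$, and hence
\begin{equation}\label{convex}
\nabla f\cdot\nabla^2\cU\,\nabla f=\sum_xV''(r_x)(d_xf-d_{x-1}f)^2\ge cN^{-2}|\nabla f|^2 .
\end{equation}
As in \cite{DMS15}, we test with $g=Af=p\cdot\nabla f$. Then $Ag=p\cdot\nabla^2f\,p-\nabla\cU\cdot\nabla f$. Put $\cL f=-\E[Ag|r]$. We show below that
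\begin{equation}\label{bochner}
\|Ag+\cL f\|^2\le2\|\cL f\|^2,\qquad\|g\|\le CN\|\cL f\|,
\end{equation}
for a class of $f$ such that the $\cL f$ are dense in the functions of $r$ with zero mean.

Granting this, put $G=\E[F|r]$. Then
$$\<G,\cL f\>=\<F-G,Ag+\cL f\>-\<F,L_Ng\>+\<F,(L_N-A)g\>.$$
The $p_x$ are eigenfunctions of $L_N-A$ with bounded eigenvalues, so the last term is at most $C\|F^-\|\|g\|$. In the periodic case, $|\<F,L_Ng\>|\le\|(L_N^*F)^-\|\|g\|$. By \eqref{vel}, \eqref{bochner} and \eqref{odd}, $\|G-\E G\|$ is therefore bounded by the right side of \eqref{poinc1} or \eqref{poinc2}. Together with \eqref{vel} this proves the proposition.

\paragraph{Proof of \eqref{bochner} for the open chain.} Take $f\in C_c^\infty(\R^{N-1})$. The operator $\cL=-\Delta+\nabla\cU\cdot\nabla$ is a weighted Laplacian for a Euclidean metric. It is essentially self-adjoint on this class \cite[Section 3.2]{BGL14} and its kernel consists of the constants, which gives the density. Since $p$ is a standard Gaussian vector, $\|Ag+\cL f\|^2=2\E|\nabla^2f|^2$ and $\|g\|^2=\E|\nabla f|^2$. Integration by parts gives Bochner's identity
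$$\|\cL f\|^2=\E|\nabla^2f|^2+\E[\nabla f\cdot\nabla^2\cU\,\nabla f],$$
and \eqref{bochner} follows from \eqref{convex}.

\paragraph{Proof of \eqref{bochner} for the periodic chain.} Put $\beta=N/2$. On the hyperplane where $\sum_xr_x$ takes its given value, put $\omega=H-\cU$, with $H$ the given value of the energy. Outside a null set of values, $\Omega=\{\omega>0\}$ is a non-empty bounded convex set with smooth boundary, and $\nu$ lives on a smooth compact manifold $\Sigma$. The law of $r$ has density proportional to $\omega^{\beta-1}$ on $\Omega$, and $|p|^2=2\omega$. Take $f\in C^\infty(\overline\Omega)$. The second and fourth moments of the uniform law on a sphere give
$$-\cL f=\frac\omega\beta\Delta f+\nabla\omega\cdot\nabla f,\qquad\|g\|^2=\frac{\E[\omega|\nabla f|^2]}\beta,\qquad\|Ag+\cL f\|^2\le\frac{2\,\E[\omega^2|\nabla^2f|^2]}{\beta(\beta+1)} .$$
The function $\rho=\omega^{\beta+1}$ vanishes on $\partial\Omega$ together with its gradient. Two integrations by parts give
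$$\int_\Omega\rho|\nabla^2f|^2=\int_\Omega\Big(\rho(\Delta f)^2+2\Delta f\,\nabla\rho\cdot\nabla f+\nabla f\cdot\nabla^2\rho\,\nabla f\Big).$$
Insert $\nabla^2\rho=\beta(\beta+1)\omega^{\beta-1}\nabla\omega\otimes\nabla\omega-(\beta+1)\omega^\beta\nabla^2\cU$. We obtain the following identity, of the type used in \cite{Ngu14}:
$$\|\cL f\|^2=\frac{\E[\omega^2|\nabla^2f|^2]}{\beta(\beta+1)}+\frac{\E[\omega^2(\Delta f)^2]}{\beta^2(\beta+1)}+\frac{\E[\omega\,\nabla f\cdot\nabla^2\cU\,\nabla f]}\beta .$$
With \eqref{convex} this proves \eqref{bochner}.

It remains to prove the density. The vector fields $A_{xy}=p_xd_y-(d_y\cU)\partial_{p_x}$ are tangent to $\Sigma$ and preserve $\nu$. Their brackets include
$$[A_{xy},A_{x'y}]=(d_y^2\cU)(p_{x'}\partial_{p_x}-p_x\partial_{p_{x'}}),\qquad[A_{xy},A_{xy'}]=(d_{y'}\cU)d_y-(d_y\cU)d_{y'} ,$$
and $d_y^2\cU>0$. We thus have all the fields $(vH)v'-(v'H)v$ with $v,v'$ among the $d_y$ and $\partial_{p_x}$, and these span the tangent space of $\Sigma$. By H\"ormander's theorem \cite{Hor67}, $\mathcal G=-N^{-1}\sum_{x,y}A_{xy}^2$ is hypoelliptic. It commutes with the action of the orthogonal group on $p$, and it equals $\cL$ on functions of $r$.

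The average of a smooth function on $\Sigma$ over this group belongs to $C^\infty(\overline\Omega)$, because a smooth radial function of $p$ is a smooth function of $|p|^2$. So a function $G(r)\in L^2(\nu)$ orthogonal to all the $\cL f$ satisfies $\mathcal GG=0$ in the sense of distributions. Then $G$ is smooth and $\sum_{x,y}\|A_{xy}G\|^2=0$. Hence $\nabla G=0$ and $G$ is constant.\qed

\subsection{Applications}
\subsubsection{Proof of proposition \ref{ness}}\label{pfness}
Here $N$ is fixed. Let $\mathcal V$ be the space of $F\in L^2(\mu)$ with $\cE(F)<\infty$, normed by $\|F\|+\cE(F)^{1/2}$.

\paragraph{The linear problem.} For $h\in L^2(\mu)$ there is a unique centered $F=\mathcal Sh\in L^2(\mu)$ such that $-\<F,L_N\Psi\>=\<h,a_1\Psi\>$ for all $\Psi\in\cC$, and $\mathcal S:L^2\to\mathcal V$ is bounded. Indeed, for $h\in\cC+\R$ and $\lambda\le1$ let $F_\lambda=(\lambda-L_N^*)^{-1}a_1^*h$. By lemma \ref{core}, $\cE(F_\lambda)\le\|h\|^2$. For $g$ linear in $p$,
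$$|\<F_\lambda,L_Ng\>|\le\lambda\|F_\lambda^-\|\|g\|+\|h\|\|a_1g\|\le C\|h\|\|g\| .$$
So $\|F_\lambda\|\le CN\|h\|$ by \eqref{poinc2}. We take a weak limit as $\lambda\to0$ and extend to all $h$ by density. Uniqueness follows from lemma \ref{core} and \eqref{poinc2}.

\paragraph{The density.} Since $L_N^\delta=L_N+\delta a_1^2$, the stationary equation for a density $\rho\in\mathcal V$ of mean one reads $\rho=1+\delta\mathcal S(a_1^*\rho)$. The map $\mathcal Sa_1^*$ is bounded on $\mathcal V$, because $\|a_1^*\rho\|^2=\|a_1\rho\|^2+\|\rho\|^2$. For small $|\delta|$ the Neumann series gives a solution $\rho=1+\delta\mathcal S(p_1)+O(\delta^2)$, and $U_N=\mathcal S(p_1)$ satisfies \eqref{UN}.

\paragraph{Positivity and uniqueness.} Call a finite signed measure $m$ a solution if $\int L_N^\delta\Psi\,dm=0$ for all $\Psi\in C_c^\infty$. We need three facts.

First, every solution has a smooth Lebesgue density. The successive brackets of $\partial_{p_1}$ with the drift produce $\partial_{r_2},\partial_{p_2},\partial_{r_3},\dots$, because $V''>0$. So the diffusion part gains a fixed fraction of a derivative in local Sobolev spaces \cite{Hor67}. The flips preserve these spaces, and we iterate.

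Second, a non-negative solution is stationary, by Echeverr\'{\i}a's theorem \cite[Theorem 4.9.17]{EK86}.

Third, a stationary law has full support, by the control argument of \cite{EPR99}. Switch off the noise, except for a force acting on $p_1$. Since $V'$ is a diffeomorphism, the state is in bijection with the derivatives of order $0,\dots,2N-2$ of $t\mapsto p_N(t)$, and every smooth function $p_N(t)$ is produced by some force. So any state can be driven to any other, and the support theorem applies.

Let $m=\rho\mu$. Kato's inequality for its smooth density gives $\int L_N^\delta\Psi\,d|m|\ge0$ for $0\le\Psi\in C_c^\infty$. The flips respect this inequality, since $\operatorname{sgn}(\rho)(\sigma_x\rho-\rho)\le\sigma_x|\rho|-|\rho|$. Thus $\Psi\mapsto\int L_N^\delta\Psi\,d|m|$ is a non-negative measure. Its mass is zero, because $|L_N^\delta\chi(H/\ell)|\le C(1+p_1^2+p_N^2)/\ell$ and $\rho\in L^2(\mu)$. So $|m|$ is a solution, and so is the positive part of $m$. The latter is non-zero, hence has full support. The open set $\{\rho<0\}$ is therefore empty, and $m$ is a stationary law.

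If there were another stationary law, the positive and negative parts of the difference would both be non-zero and stationary. They would have continuous densities and full support, which is impossible.\qed

\begin{thebibliography}{MPPT78}

\bibitem[BGL14]{BGL14}
D.~Bakry, I.~Gentil, and M.~Ledoux.
\newblock {\em Analysis and Geometry of Markov Diffusion Operators}.
\newblock Springer, 2014.

\bibitem[BLLO09]{BLLO09}
F.~Bonetto, J.~L. Lebowitz, J.~Lukkarinen, and S.~Olla.
\newblock Heat conduction and entropy production in anharmonic crystals with self-consistent stochastic reservoirs.
\newblock {\em J. Stat. Phys.}, 134:1097--1119, 2009.

\bibitem[BLR00]{BLR00}
F.~Bonetto, J.~L. Lebowitz, and L.~Rey-Bellet.
\newblock Fourier's law: a challenge to theorists.
\newblock In {\em Mathematical Physics 2000}, pages 128--150. Imperial College Press, 2000.

\bibitem[BO05]{BO05}
C.~Bernardin and S.~Olla.
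\newblock Fourier's law for a microscopic model of heat conduction.
\newblock {\em J. Stat. Phys.}, 121:271--289, 2005.

\bibitem[BO11]{BO11}
C.~Bernardin and S.~Olla.
\newblock Transport properties of a chain of anharmonic oscillators with random flip of velocities.
\newblock {\em J. Stat. Phys.}, 145:1224--1255, 2011.

\bibitem[DMS15]{DMS15}
J.~Dolbeault, C.~Mouhot, and C.~Schmeiser.
\newblock Hypocoercivity for linear kinetic equations conserving mass.
\newblock {\em Trans. Amer. Math. Soc.}, 367:3807--3828, 2015.

\bibitem[EK86]{EK86}
S.~N. Ethier and T.~G. Kurtz.
\newblock {\em Markov Processes: Characterization and Convergence}.
\newblock Wiley, 1986.

\bibitem[EPR99]{EPR99}
J.-P. Eckmann, C.-A. Pillet, and L.~Rey-Bellet.
\newblock Entropy production in nonlinear, thermally driven Hamiltonian systems.
\newblock {\em J. Stat. Phys.}, 95:305--331, 1999.

\bibitem[FFL94]{FFL94}
J.~Fritz, T.~Funaki, and J.~L. Lebowitz.
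\newblock Stationary states of random Hamiltonian systems.
\newblock {\em Probab. Theory Related Fields}, 99:211--236, 1994.

\bibitem[GOS01]{GOS01}
G.~Giacomin, S.~Olla, and H.~Spohn.
\newblock Equilibrium fluctuations for $\nabla\varphi$ interface model.
\newblock {\em Ann. Probab.}, 29:1138--1172, 2001.

\bibitem[H\"or67]{Hor67}
L.~H\"ormander.
\newblock Hypoelliptic second order differential equations.
\newblock {\em Acta Math.}, 119:147--171, 1967.

\bibitem[Jan01]{Jan01}
E.~Janvresse.
\newblock Spectral gap for Kac's model of Boltzmann equation.
\newblock {\em Ann. Probab.}, 29:288--304, 2001.

\bibitem[LO12]{LO12}
C.~Liverani and S.~Olla.
\newblock Toward the Fourier law for a weakly interacting anharmonic crystal.
\newblock {\em J. Amer. Math. Soc.}, 25:555--583, 2012.

\bibitem[LOV02]{LOV02}
C.~Landim, S.~Olla, and S.R.S. Varadhan.
\newblock Finite-dimensional approximation of the self-diffusion coefficient for the exclusion process.
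\newblock {\em Ann. Probab.}, 30:483--508, 2002.

\bibitem[MPPT78]{MPPT78}
C.~Marchioro, A.~Pellegrinotti, M.~Pulvirenti, and L.~Triolo.
\newblock Velocity of a perturbation in infinite lattice systems.
\newblock {\em J. Stat. Phys.}, 19:499--510, 1978.

\bibitem[MT97]{MT97}
F.~Murat and L.~Tartar.
\newblock $H$-convergence.
\newblock In {\em Topics in the Mathematical Modelling of Composite Materials}, pages 21--43. Birkh\"auser, 1997.

\bibitem[Ngu14]{Ngu14}
V.~H. Nguyen.
\newblock Dimensional variance inequalities of Brascamp--Lieb type and a local approach to dimensional Pr\'ekopa's theorem.
\newblock {\em J. Funct. Anal.}, 266:931--955, 2014.

\bibitem[Oll19]{Oll19}
S.~Olla.
\newblock Role of conserved quantities in Fourier's law for diffusive mechanical systems.
\newblock {\em C. R. Physique}, 20:429--441, 2019.

\bibitem[OS13]{OS13}
S.~Olla and M.~Sasada.
\newblock Macroscopic energy diffusion for a chain of anharmonic oscillators.
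\newblock {\em Probab. Theory Related Fields}, 157:721--775, 2013.

\bibitem[Owh03]{Owh03}
H.~Owhadi.
\newblock Approximation of the effective conductivity of ergodic media by periodization.
\newblock {\em Probab. Theory Related Fields}, 125:225--258, 2003.

\bibitem[RS75]{RS75}
M.~Reed and B.~Simon.
\newblock {\em Methods of Modern Mathematical Physics II}.
\newblock Academic Press, 1975.

\bibitem[Sim13]{Sim13}
M.~Simon.
\newblock Hydrodynamic limit for the velocity-flip model.
\newblock {\em Stochastic Process. Appl.}, 123:3623--3662, 2013.

\bibitem[Var93]{Var93}
S.R.S. Varadhan.
\newblock Nonlinear diffusion limit for a system with nearest neighbor interactions II.
\newblock In {\em Asymptotic Problems in Probability Theory}, Pitman Res. Notes Math. 283, pages 75--128. Longman, 1993.

\end{thebibliography}
\end{document}
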